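# The Singer conjecture for Kähler manifolds with linear fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Singer conjecture for aspherical compact Kähler manifolds whose fundamental group is linear over some field. We also prove the Arapura–Maxim–Wang inequalities $(-1)^{n-p}\chi(X,\Omega^p_X)\ge 0$ for every compact Kähler $n$-fold with a large linear representation. The main tool is an $L^2$ analogue of Hamm's theorem on $q$-complete spaces.

## 1. Introduction

The Singer conjecture predicts that the $L^2$-Betti numbers of the universal cover of a closed aspherical manifold vanish outside the middle degree [Lü, Ch. 11].

Let $X$ be a connected compact Kähler manifold of dimension $n$. A representation $\rho$ of $\pi_1X$ is *large* if $\rho(f_*\pi_1F)$ is infinite for every nonconstant holomorphic map $f:F\to X$ from a connected compact Kähler manifold. This is equivalent to the usual condition on normalizations of subvarieties.

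**Theorem A.** *Suppose that $X$ has a large representation $\rho:\pi_1X\to GL_N(K)$, where $K$ is any field. Let $\Pi$ be a normal subgroup of $\pi_1X$, contained in every subgroup of finite index, such that $\Gamma=\pi_1X/\Pi$ is sofic. Put $M=\widetilde X/\Pi$. Then*
$$b_k^{(2)}(M;\Gamma)=0\qquad\text{for all }k\ne n.$$

Residually finite groups are sofic, so one can always take for $\Pi$ the intersection $\Pi_0$ of all finite-index subgroups. If $\pi_1X$ is residually finite, then $M=\widetilde X$.

**Corollary B.**

1. *The Singer conjecture holds for every aspherical compact Kähler manifold whose fundamental group is linear over some field.*
2. *If $X$ has a large linear representation, then $(-1)^{n-p}\chi(X,\Omega_X^p)\ge0$ for all $p$.*
3. *Under the same hypothesis, $b_k(X_i)/\deg(X_i/X)\to0$ for $k\neq n$ along every tower of finite Galois covers with $\bigcap\pi_1X_i=\Pi_0$.*

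Part 2 proves [AMW, Conjecture 1.2] for aspherical Kähler manifolds with linear fundamental group. We make no claim about manifolds without a large linear representation.

### Previous results

Vanishing outside the middle degree was known in the following cases:

- The Kähler form has a bounded primitive on $\widetilde X$ (Gromov [Gr]), or one of linear growth (Cao–Xavier [CX], Jost–Zuo [JZ]). Eyssidieux [E1] extended Gromov's method to variations of Hodge structure.
- $X$ is projective, with semismall Albanese map and residually finite fundamental group (Di Cerbo–Lombardi [DL]).
- $X$ is an aspherical Kähler surface; see [ADL]. A recent preprint [OA] treats all closed aspherical manifolds of real dimension four.

For general linear groups, the best results I know are due to Deng and Wang, for projective $X$. Given a large representation over any field, they prove $(-1)^n\chi(X)\ge0$, and more generally that perverse sheaves have nonnegative Euler characteristic [DW1]. Given a generically large complex representation, they prove that $L^2$ holomorphic $p$-forms vanish for $p<n$, so that $\chi(K_X)\geq 0$ [DW2]. The latter result builds on [JZ].

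Theorem A gives vanishing in every bidegree $(p,q)$ with $p+q\neq n$, in every characteristic, and without projectivity.

### Method

We adapt the mechanism of Rogov's paper [Ro]. He maps a variety to a higher Albanese manifold and shows that this target is $q$-complete, starting from a squared norm in the noncompact directions. Hamm's theorem then converts convexity into vanishing: a $q$-complete space of dimension $n$ has no cohomology above degree $n+q$.

Our targets are symmetric spaces and buildings, and our convex function is the squared distance. Hamm's theorem does not control $L^2$ cohomology, so we prove a replacement, Theorem C.

Convexity gives only an inequality $i\partial\bar\partial r^2\ge\sigma$. This suffices for a $(p,0)$-form $\alpha$, because $i^{p^2}\alpha\wedge\bar\alpha$ is positive [JZ, DW2]. For other bidegrees we deform the metric by the convex function and show that the mass of a harmonic form cannot escape. This is the main new step.

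The division into non-archimedean, archimedean and unipotent parts, and the use of spectral covers, come from work of Katzarkov, Zuo, Eyssidieux and others on the Shafarevich conjecture; see [E2, EKPR].

## 2. Null classes

In §§2–4, $(Y,\omega)$ is a connected compact Kähler $n$-fold and $M_Y\to Y$ is a Galois covering with countable group $\Gamma$. It need not be connected. Forms on $Y$ are identified with their lifts.

Let $\mathcal E$ be the $L^2$ closure of the differentials of compactly supported smooth forms on $M_Y$. Reduced $L^2$ cohomology is the space of closed $L^2$ forms modulo $\mathcal E$. It depends only on the bi-Lipschitz class of the metric.

We use the standard facts about complete Kähler manifolds [Gr; De, Ch. VIII]. Each class has a unique harmonic representative. Harmonic $L^2$ forms are killed by $\partial,\bar\partial$ and their adjoints, and they satisfy the Hodge decomposition and hard Lefschetz. If $\xi$ and $d\xi$ are in $L^2$, then $d\xi\in\mathcal E$.

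Call a smooth closed form $\gamma$ on $Y$ *null* if $\gamma\wedge\cdot$ is zero on reduced $L^2$ cohomology. Equivalently,
$$\int_{M_Y}\gamma\wedge\alpha\wedge\beta=0$$
for all closed $L^2$ forms $\alpha,\beta$. The integral depends only on the three cohomology classes.

**(N1)** Null classes form an ideal of $H^*(Y,\mathbb C)$, stable under conjugation and under taking Hodge components. For the last assertion, test against harmonic $\alpha,\beta$ of pure type.

**(N2)** Let $p:Y'\to Y$ be a generically finite surjection of compact Kähler manifolds. If $p^*\gamma$ is null for the pulled-back covering, then $\gamma$ is null. Indeed, by elliptic estimates the suprema of a harmonic $L^2$ form over the translates of a compact set are square summable. Its pullback is therefore $L^2$, and pulling back multiplies the integral by $\deg p$.

**(N3)** If $\omega^{q+1}$ is null, then reduced $L^2$ cohomology vanishes for $|k-n|>q$. This follows from hard Lefschetz.

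## 3. An $L^2$ analogue of Hamm's theorem

We abbreviate plurisubharmonic to psh.

**Theorem C.** *Let $\sigma\ge0$ be a smooth $(1,1)$-form on $Y$. Suppose that $M_Y$ carries a Lipschitz psh function $r\ge0$ with $i\partial\bar\partial r^2\ge\sigma$ as currents. Then every smooth closed form $\gamma$ on $Y$ satisfying*
$$\lim_{t\to\infty}\ \sup_Y|\gamma|_{\omega+t\sigma}=0$$
*is null. In particular:*

- *(a) $\sigma$ is null if it is closed;*
- *(b) a holomorphic $1$-form $\lambda$ is null if $i\lambda\wedge\bar\lambda\le C\sigma$;*
- *(c) if $\sigma$ has rank at least $n-q$ everywhere, then $b_k^{(2)}(M_Y;\Gamma)=0$ for $|k-n|>q$.*

The first lemma bounds how fast the mass of a harmonic form moves when the metric changes.

**Lemma 1.** *Let $\Phi$ be a smooth real function on $M_Y$ with $d\Phi$ and $\partial\bar\partial\Phi$ bounded. Suppose that $\omega_s=\omega+s\,i\partial\bar\partial\Phi\ge\omega/2$ for $0\le s\le t$. Let $\alpha_s$ be the $\omega_s$-harmonic representative of a fixed reduced class, and put $\mu_s=|\alpha_s|_s^2\,dV_s$. Then, for every bounded real Lipschitz function $G$,*
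$$\Big|\frac d{ds}\int G\,d\mu_s\Big|\le2\Big(\int|d\Phi|_s^2\,d\mu_s\Big)^{1/2}\Big(\int|dG|_s^2\,d\mu_s\Big)^{1/2}.$$
*In particular, $\|\alpha_s\|_s$ is constant.*

*Proof.* The metrics $\omega_s$ are complete and bi-Lipschitz to $\omega$. Their $L^2$ inner products vary smoothly in operator norm. Hence so does the orthogonal projection $P_s$ onto the fixed subspace $\mathcal E$, and $\alpha_s=\alpha_0-P_s\alpha_0$ is differentiable. Fix $s$ and drop it from the notation.

Let $\Lambda$ be the adjoint of $\omega_s\wedge\cdot$, and put $T=[\Lambda,\,i\partial\bar\partial\Phi\wedge\cdot\,]$. At a point, diagonalize $i\partial\bar\partial\Phi$ with eigenvalues $c_j$. Then $T$ multiplies $dz_I\wedge d\bar z_J$ by
$$\sum_jc_j-\sum_{j\in I}c_j-\sum_{j\in J}c_j .$$
This is also the logarithmic derivative of $|dz_I\wedge d\bar z_J|^2dV$. So the derivative of the inner product is $\langle T\cdot,\cdot\rangle$.

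We have $\dot\alpha\in\mathcal E$. Differentiating the condition $\alpha\perp\mathcal E$ therefore gives $\dot\alpha=-PT\alpha$. Hence
$$\frac d{ds}\int G\,d\mu=\operatorname{Re}\langle T\alpha,v\rangle,\qquad v=(1-2P)(G\alpha).\tag{1}$$

Put $Q(\xi)=\|d\xi\|^2+\|d^*\xi\|^2$. Since $dP=0$ and $d^*(1-P)=0$, the reflection $1-2P$ preserves $Q$ and its domain. Since $\alpha$ is closed and coclosed,
$$Q(v)=Q(G\alpha)=\int|dG|^2\,d\mu.\tag{2}$$

Both $\alpha$ and $\Lambda\alpha$ are killed by $\partial$ and $\bar\partial$. The Kähler identities $[\Lambda,\partial]=i\bar\partial^*$ and $[\Lambda,\bar\partial]=-i\partial^*$ give the pointwise identity
$$T\alpha=[\Lambda,i\partial\bar\partial](\Phi\alpha)=\partial a-\bar\partial^*b,\qquad a=\partial^*(\Phi\alpha),\quad b=\bar\partial(\Phi\alpha).$$
Here $|a|,|b|\le|d\Phi||\alpha|$, because $\partial^*\alpha=\bar\partial\alpha=0$. For compactly supported smooth $\xi$, the equality $\Delta_d=2\Delta_\partial=2\Delta_{\bar\partial}$ yields
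$$|\langle T\alpha,\xi\rangle|\le\|a\|\|\partial^*\xi\|+\|b\|\|\bar\partial\xi\|\le2\Big(\int|d\Phi|^2d\mu\Big)^{1/2}Q(\xi)^{1/2}.$$
By completeness, such $\xi$ are dense in the domain of $Q$. So the estimate holds for $\xi=v$, and (1) and (2) give the inequality. For the last assertion take $G=1$. ∎

**Lemma 2.** *Under the hypotheses of Theorem C there is a constant $C$ with the following property. For all large $R$ and all $\varepsilon>0$ there is a smooth real $\Phi$, with $\partial\bar\partial\Phi$ bounded, such that*

- $|d\Phi|\le C(1+\min(r,R))$;
- $i\partial\bar\partial\Phi\ge-\varepsilon\omega$ *everywhere;*
- $i\partial\bar\partial\Phi\ge\sigma-\varepsilon\omega$ *on* $\{r\le R/2\}$.

*Proof.* Put $\varphi=r^2$ where $r\le R$, and $\varphi=2Rr-R^2$ elsewhere. This is a convex increasing function of $r$, hence psh. Its local Lipschitz constant is at most $C(1+\min(r,R))$. We smooth it by Richberg's method.

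Choose finitely many charts $\{|z_a|<3\}$ on $Y$ whose unit balls cover $Y$, and lift them to $M_Y$. On each lifted ball $\{|z_a|<2\}$ put
$$\varphi_a=\varphi*\kappa_\delta-\varepsilon'|z_a|^2,$$
where $\kappa_\delta$ is a mollifier. First choose $\varepsilon'\le1$ with $\varepsilon' i\partial\bar\partial|z_a|^2\le\varepsilon\omega/2$. Then choose $\delta<1$ so that $|\varphi*\kappa_\delta-\varphi|<\varepsilon'/4$ and $\sigma*\kappa_\delta\ge\sigma-\varepsilon\omega/2$. These choices are uniform in $a$. Each $\varphi_a$ satisfies the three estimates, and their second derivatives are uniformly bounded.

Let $\Phi$ be the regularized maximum, with parameter $\varepsilon'/4$, of those $\varphi_a$ defined at the given point [De, I.5.18]. The function $\varphi_a$ does not contribute where $|z_a|^2>3$, so $\Phi$ is smooth. Its differential is a convex combination of the $d\varphi_a$, and its Levi form dominates the same combination of their Levi forms. Its second derivatives are bounded because the cover has bounded multiplicity. ∎

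*Proof of Theorem C.* Let $\alpha,\beta$ be harmonic $L^2$ forms. Fix $t>0$ and take $\Phi$ from Lemma 2 with $\varepsilon=1/(2t)$. Then $\omega_s\ge\omega/2$ for $s\le t$, and $\omega_t\ge(\omega+t\sigma)/2$ on $\{r\le R/2\}$.

Put $G=(1+\min(r,R))^2$. Both $|dG|_s^2$ and $|d\Phi|_s^2$ are at most $CG$, with $C$ independent of $R$ and $t$. Lemma 1 and Grönwall's inequality give
$$\mu_t\{r>R/2\}\le\frac4{R^2}\int G\,d\mu_t\le4e^{2Ct}\int\frac G{R^2}\,d\mu_0 .$$
The right side tends to $0$ as $R\to\infty$, by dominated convergence.

Now compute $\int\gamma\wedge\alpha\wedge\beta$ using the representatives $\alpha_t,\beta_t$. By Lemma 1 their $\omega_t$-norms are $\|\alpha\|$ and $\|\beta\|$. Splitting the integral at $r=R/2$ gives
$$\Big|\int\gamma\wedge\alpha\wedge\beta\Big|\le C_n\sup|\gamma|_{\omega+t\sigma}\,\|\alpha\|\|\beta\|+C_n\sup|\gamma|_\omega\;\mu_t\{r>R/2\}^{1/2}\,\|\beta\| .$$
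Let $R\to\infty$ and then $t\to\infty$. This shows that $\gamma$ is null.

In cases (a), (b) and (c), the norms of $\sigma$, $\lambda$ and $\omega^{q+1}$ with respect to $\omega+t\sigma$ are $O(t^{-1})$, $O(t^{-1/2})$ and $O(t^{-1})$ respectively. For (c), apply (N3). ∎

## 4. Two consequences of soficity

Let $\Gamma$ be sofic. We use two theorems on the von Neumann rank of a matrix over $\mathbb C[\Gamma]$.

- The rank is unchanged when a field automorphism of $\mathbb C$ is applied to the coefficients (Jaikin-Zapirain [Ja]).
- For a representation $\tau:\Gamma\to GL_m(\mathbb C)$, substituting $\tau(g)g$ for each $g\in\Gamma$ multiplies the rank by $m$ (Boschheidgen–Jaikin-Zapirain [BJ, Theorem 1.1]).

**Lemma 3.** *(a) The null classes in $H^1(Y,\mathbb C)$ form the complexification of a rational Hodge substructure.*

*(b) Suppose that every complex local system on $Y$ comes from a representation of $\Gamma$. If $a,a'$ are closed $1$-forms with values in dual local systems $V,V^*$, then the scalar $2$-form $\langle a\wedge a'\rangle$ is null.*

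*Proof.* Let $b(V)$ be the total von Neumann dimension of the reduced $L^2$ cohomology of $M_Y$ with coefficients in $V$, for a metric lifted from $Y$. By the $L^2$ de Rham theorem [Sh], this cohomology is computed by a triangulation of $Y$, naturally in $V$. The differentials are then matrices over $\mathbb C[\Gamma]$. So $b(V)$ is invariant under $\operatorname{Aut}(\mathbb C)$, and $b(V)=\operatorname{rk}(V)\,b(\mathbb C)$ if $V$ comes from $\Gamma$.

A class $a\in H^1(Y,V)$ defines an extension $0\to V\to E_a\to\mathbb C\to0$. The long sequence in reduced $L^2$ cohomology is weakly exact [Lü, Theorem 1.21], and its connecting map is $a\wedge\cdot$. By additivity of dimension, this map vanishes in all degrees if and only if
$$b(E_a)=b(V)+b(\mathbb C).\tag{3}$$

For $V=\mathbb C$, condition (3) is invariant under $\operatorname{Aut}(\mathbb C)$. So the null subspace of $H^1(Y,\mathbb C)$ is defined over $\mathbb Q$, and (N1) gives (a). In case (b), condition (3) always holds, and multiplication by $\langle a\wedge a'\rangle$ factors through $a\wedge\cdot$. ∎

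## 5. Null classes from the semisimple part

From now on $X,\rho,\Gamma,M$ are as in Theorem A. Finitely generated linear groups are residually finite, so every linear representation of $\pi_1X$ factors through $\Gamma$. In particular Lemma 3(b) applies to $X$.

We may assume that $K$ is finitely generated and that $\rho$ is block triangular with absolutely irreducible diagonal blocks. Let $\rho^{ss}$ be the sum of these blocks. A *place* $\iota$ will mean an embedding of $K$ into $\mathbb C$ or into a non-archimedean local field.

### Harmonic maps

Each place gives an $\iota\rho^{ss}$-equivariant Lipschitz map $u_\iota:M\to\Delta_\iota$ to a CAT(0) space.

**Complex places** [Co, Si]. Here $\Delta_\iota=GL_N(\mathbb C)/U(N)$, and $u_\iota$ is a pluriharmonic metric on the flat bundle, chosen so that the blocks are orthogonal. On a compact Kähler manifold such a metric exists exactly when the representation is semisimple. It is real analytic.

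The flat connection is $\nabla+\theta+\theta^*$, where $\nabla$ is unitary and $\theta$ is a $(1,0)$-form with $\nabla\theta=0$ and $\theta\wedge\theta=0$. Up to a constant, $du_\iota$ is $\theta+\theta^*$. The form
$$\sigma_\iota=i\operatorname{tr}(\theta\wedge\theta^*)$$
is closed and semipositive, with kernel $\ker\theta$. Put $P_\iota(T)=\det(T-\theta)$.

**Non-archimedean places** [GS, §§6–7; KS, §2]. Here $\Delta_\iota$ is the product, over the blocks, of the building of $PGL$ and a line on which the block acts through $\log|\det|$. An irreducible block fixes no point at infinity of its building, so an equivariant harmonic map exists.

Outside a closed set $S$ of Hausdorff codimension at least two, $u_\iota$ maps locally into an apartment $\mathbb R^N$, with pluriharmonic coordinates $u_1,\dots,u_N$. These are well defined up to permutation and translation. Put $P_\iota(T)=\prod_j(T-\partial u_j)$.

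A closed set of zero $(2n-1)$-dimensional measure admits cutoff functions whose gradients tend to zero in $L^1_{loc}$. It is therefore removable for bounded holomorphic functions. It is also removable for inequalities $i\partial\bar\partial\varphi\ge\sigma$ with $\varphi$ locally Lipschitz and $\sigma$ smooth. In particular, $P_\iota$ extends across $S$.

In both cases the coefficients of $P_\iota$ are holomorphic symmetric differentials on $X$. At each point, $P_\iota=\prod_j(T-\lambda_j)$ for covectors $\lambda_j$, which we call the *spectral covectors*.

Fix $o\in\Delta_\iota$ and put $r_\iota=\operatorname{dist}(u_\iota,o)$. Along unit-speed geodesics in a CAT(0) space, the distance to $o$ is convex and its square has second derivative at least $2$. Hence $r_\iota$ is Lipschitz and psh, and for some $c>0$:
$$i\partial\bar\partial r_\iota^2\ge c\,\sigma_\iota\ge c\sum_ji\lambda_j\wedge\bar\lambda_j\qquad(\iota\text{ complex}),\tag{4}$$
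$$i\partial\bar\partial r_\iota^2\ge c\sum_ji\lambda_j\wedge\bar\lambda_j\quad\text{off }S\qquad(\iota\text{ non-archimedean}).\tag{5}$$
The second inequality in (4) is Schur's inequality for eigenvalues. By Theorem C(a), **$\sigma_\iota$ is null** for every complex place.

### Spectral covers

Let $Y$ be a connected compact Kähler manifold. A rational Hodge substructure $W\subset H^1(Y)$ defines a holomorphic map $\psi_W:Y\to A_W$ to a quotient of the Albanese torus, with $\psi_W^*$ identifying $H^1(A_W)$ with $W$. For a holomorphic map $g$ from a connected compact Kähler manifold to $Y$, the composite $\psi_W\circ g$ is constant if and only if $g^*W=0$.

**Proposition 4.** *For each place $\iota$ there exist:*

- *a normal finite Galois branched cover $X_\iota\to X$, with group $G_\iota$;*
- *a $G_\iota$-equivariant holomorphic map $\psi_\iota:X_\iota\to A_\iota$ to a compact torus with Kähler form $\omega_\iota$;*
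- *a null class $\eta_\iota\in H^{1,1}(X,\mathbb R)$ whose pullback to $X_\iota$ is $\psi_\iota^*[\omega_\iota]$.*

*Let $s_\iota:X\to A_\iota/G_\iota$ be the induced map. Let $f:F\to X$ be a holomorphic map from a connected compact Kähler manifold, with $s_\iota\circ f$ constant. Then all spectral covectors vanish on $df(TF)$. If $\iota$ is non-archimedean, then $\iota\rho^{ss}(f_*\pi_1F)$ is bounded.*

*Proof.* The ordered tuples of spectral covectors form an analytic subset of $(T^*X)^{\oplus N}$, finite over $X$. Let $X_\iota$ be the normalization of a component dominating $X$. It is Galois over $X$, and its group permutes the covectors.

Let $Y\to X_\iota$ be an equivariant projective resolution, and let $p:Y\to X$ be the composite. Then $Y$ is Kähler. The $\lambda_j$ become sections of $p^*\Omega_X^1$, and so define holomorphic $1$-forms on $Y$.

On $M_Y=Y\times_XM$, the pullback $r$ of $r_\iota$ is Lipschitz and psh. It satisfies $i\partial\bar\partial r^2\ge c\sum i\lambda_j\wedge\bar\lambda_j$. This follows from (4) or (5) away from the critical locus of $p$ and the preimage of $S$, and these sets are removable. By Theorem C(b), each $\lambda_j$ is null on $Y$.

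Let $W$ be the smallest rational Hodge substructure of $H^1(Y)$ whose complexification contains all the $\lambda_j$. By Lemma 3(a), **all of $W$ is null**. Put $A_\iota=A_W$. The group $G_\iota$ acts affinely on it. Choose $\omega_\iota$ invariant under $G_\iota$ and under translations. Then $\psi_W^*\omega_\iota$ is a sum of products of null $1$-forms, so it is null.

By minimality of $W$, for $g$ as above,
$$\psi_W\circ g\text{ is constant}\iff g^*\lambda_j=0\text{ for all }j.\tag{6}$$
The fibres of $Y\to X_\iota$ are connected, and the $\lambda_j$ vanish on resolutions of their components. So $\psi_W$ descends to a map $\psi_\iota$ on the normal space $X_\iota$.

The invariant class $\psi_\iota^*[\omega_\iota]$ is the pullback of a class $\eta_\iota\in H^2(X,\mathbb R)$. This class has type $(1,1)$ because $p^*$ is injective and preserves types. It is null by (N2).

Now suppose that $s_\iota\circ f$ is constant. Resolve a component of $F\times_XY$ dominating $F$. Its image in $A_\iota$ lies in a finite orbit, so it is a point. By (6), the spectral covectors vanish on $df(TF)$.

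Finally, let $\iota$ be non-archimedean. The function $|v|_\iota=(\sum_j|\lambda_j(v)|^2)^{1/2}$ is continuous on $TX$. For a smooth path $\ell$ in a chart of $M$,
$$\operatorname{dist}\big(u_\iota(\ell(0)),u_\iota(\ell(1))\big)\le C\int_0^1|\ell'|_\iota .$$
Indeed, by Fubini almost every small translate of $\ell$ meets $S$ in a null set of times. The estimate holds for those translates because $u_\iota$ is Lipschitz, and it follows for $\ell$ by continuity.

So $u_\iota$ is constant on the image of $\widetilde F$. The group $\iota\rho^{ss}(f_*\pi_1F)$ fixes a point of $\Delta_\iota$, and is therefore bounded. ∎

## 6. Null classes from the unipotent part

We use Simpson's Hodge theory for a flat bundle with pluriharmonic metric [Si, §2]. The connection is $D=D'+D''$, where $D'=\nabla^{1,0}+\theta^*$ and $D''=\nabla^{0,1}+\theta$. These operators square to zero, anticommute, and satisfy the Leibniz rule. The three Laplacians are proportional and commute with $\omega\wedge\cdot$. A form that is $D'$-exact and $D''$-closed is $D'D''$-exact.

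**Proposition 5.** *Suppose that $\operatorname{char}K=0$. Let $f:L\to X$ be a generically immersive holomorphic map from a connected compact Kähler manifold, with $\rho^{ss}$ trivial on $\pi_1L$. Then there is a null closed smooth $(1,1)$-form $\sigma\geq0$ on $X$ such that $f^*\sigma$ is positive definite on a dense open set.*

*Proof.* **Step 1: null forms.** For a complex place $\iota$, let $V_\iota=\operatorname{End}(\iota\rho^{ss})$ with the induced metric. This local system is self-dual. Write $\{\cdot,\cdot\}$ for the sesquilinear pairing of $V_\iota$-valued forms.

For a harmonic $V_\iota$-valued $1$-form $a$ on $X$, define the $V_\iota^*$-valued form
$$a'=\{\,\cdot\,,a^{1,0}-a^{0,1}\}.$$
The conjugate-linear Hodge star sends $a$ to a nonzero constant multiple of $\omega^{n-1}\wedge a'$, which is therefore harmonic. Multiplication by $\omega^{n-1}$ commutes with the Laplacian and is injective on $1$-forms. So $a'$ is harmonic, and hence closed.

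By Lemma 3(b) and (N1), the form
$$\sigma_a=\operatorname{Re}\big(i\{a,a^{1,0}-a^{0,1}\}\big)=i\{a^{1,0},a^{1,0}\}-i\{a^{0,1},a^{0,1}\}$$
is closed and null. It is a semipositive $(1,1)$-form.

**Step 2: a torus.** On $L$ the flat bundle of $\iota\rho^{ss}$ is trivial. Its metric is constant, by (4) and the maximum principle. Let $W\subset H^1(L,\mathbb C)$ be spanned by the classes of the components $w$ of the forms $f^*a$ in flat orthonormal frames, as $\iota$ and $a$ vary.

Equivalently, $W$ is spanned by the matrix entries of all $V_\iota$-valued cocycles on $\pi_1X$, restricted to $\pi_1L$. So $W$ is stable under $\operatorname{Aut}(\mathbb C)$ and is defined over $\mathbb Q$.

The components of $f^*a'$ are the conjugates of $w^{1,0}-w^{0,1}$. They are closed, and their classes lie in $W$ by self-duality. Hence $w^{1,0}$ and $w^{0,1}$ are closed, with classes in $W$. Thus $W$ is a Hodge substructure.

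Choose finitely many $a$ whose components span $W$, and let $\sigma$ be the sum of their forms $\sigma_a$. Then $\ker f^*\sigma=\ker d\psi_W$. It remains to show that $\psi_W$ is generically finite onto its image.

**Step 3: the fibres.** Let $L'$ be a connected component of a general fibre of $\psi_W$. Every harmonic $V_\iota$-valued $1$-form on $X$ pulls back to zero on $L'$. We show that $\rho$ is trivial on $\pi_1L'$. This uses the standard gauge argument of Goldman–Millson and Simpson; compare [HC, §2].

Fix a complex place, and let $\bigoplus E_i$ be the block decomposition of the flat bundle of $\iota\rho^{ss}$. The connection of $\iota\rho$ has the form $D+\sum_{j\ge1}B_j$, where $B_j$ is a $1$-form with values in $\mathfrak n_j=\bigoplus_i\operatorname{Hom}(E_i,E_{i-j})$. Flatness says that
$$DB_j=-\sum_{0<i<j}B_i\wedge B_{j-i}.\tag{7}$$

We arrange inductively that $D'B_j=0$ on $X$. If this holds for smaller indices, then (7) gives $D''D'B_j=0$. So $D'B_j=D'D''g=D'Dg$ for a section $g$ of $\mathfrak n_j$. The gauge transformation $1-g$ replaces $B_j$ by $B_j-Dg$ and leaves the earlier terms unchanged.

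Now $B_j=a_j+D'g_j$ with $a_j$ harmonic. On $L'$ this reads $B_j=\partial g_j$. If the earlier terms vanish on $L'$, then (7) shows that $g_j$ is pluriharmonic there, hence constant. By induction all $B_j$ vanish on $L'$.

So $\rho$ is trivial on $\pi_1L'$. Since $\rho$ is large and $f$ is generically immersive, $L'$ is a point. ∎

## 7. Proof of Theorem A

By (N3), it suffices to find a null Kähler class on $X$.

The sets $\{(x,y):s_\iota(x)=s_\iota(y)\}$ are analytic in the compact space $X\times X$. Their intersection over all places therefore equals their intersection over some finite set $\Sigma$.

Let $\mathcal C\subset H^{1,1}(X,\mathbb R)$ be the convex cone generated by the $\eta_\iota$ with $\iota\in\Sigma$, and by the classes of all null closed smooth semipositive $(1,1)$-forms. Every class in $\mathcal C$ is null.

Let $Z\subset X$ be an irreducible subvariety of dimension $d>0$. Resolving a component of a fibre product, we obtain a connected compact Kähler manifold $Z'$ and a generically finite surjection $Z'\to Z$ that lifts to $X_\iota$ for every $\iota\in\Sigma$. On $Z'$, every class of $\mathcal C$ has a smooth semipositive representative.

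**Claim.** *Some $\eta_Z\in\mathcal C$ satisfies $\int_Z\eta_Z^d>0$.*

It suffices to find such a representative on $Z'$ that is positive definite at one point. Let $U\subset Z'$ be the dense Zariski open set where $Z'\to X$ is an immersion.

**Step 1: integrality on fibres.** Let $\kappa$ be the pullback of $\sum\omega_\iota$ under $Z'\to\prod_{\iota\in\Sigma}A_\iota$. It represents $\sum\eta_\iota$. Choose a connected component $F$ of a general fibre, meeting $U$. It is smooth, and $\ker\kappa=TF$ along $F$. Let $H$ be the image of $\pi_1F$ in $\pi_1X$.

By the choice of $\Sigma$, the map $s_\iota$ is constant on $F$ for every place $\iota$. By Proposition 4, for $h\in H$ the coefficients of the characteristic polynomial of $\rho(h)$ have absolute value at most $1$ at every non-archimedean place.

These coefficients are therefore integral over the prime ring. Indeed, suppose that $x\in K$ is not integral. If $x$ is algebraic, choose a finite place of $\mathbb Q(x)$ with $|x|>1$. If $x$ is transcendental, send it to a transcendental element of $\mathbb Q_p$ or $\mathbb F_p((t))$ of absolute value greater than $1$. Local fields have infinite transcendence degree, so in either case the embedding extends to $K$ after a finite extension of the target.

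**Step 2: positive characteristic.** If $\operatorname{char}K>0$, the eigenvalues of each $\rho(h)$ are roots of unity, so $\rho(h)$ has finite order. A finitely generated linear torsion group is finite. By largeness $F$ is a point, and $\kappa$ proves the Claim.

Assume from now on that $\operatorname{char}K=0$.

**Step 3: discreteness.** The algebraic closure $k$ of $\mathbb Q$ in $K$ is a number field. Choose complex places $\iota_1,\dots,\iota_m$ extending all embeddings of $k$, and put $\rho_\infty=(\iota_j\rho^{ss})_j$. We show that $\rho_\infty(H)$ is discrete.

The restriction $\iota_1\rho^{ss}|_H$ has a pluriharmonic metric on $F$, so it is semisimple. Its image therefore spans a semisimple algebra, on which the trace form is nondegenerate. Choose $h_1,\dots,h_l\in H$ giving a basis of this algebra.

For $h\in H$, the matrix $\rho^{ss}(h)$ is determined by the numbers $\operatorname{tr}\rho(hh_i)\in\mathcal O_k$. If $\rho_\infty(h)$ stays in a compact set, all conjugates of these algebraic integers are bounded. This leaves finitely many possibilities, as required.

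**Step 4: a compact leaf.** Let $\bar F\to F$ be the Galois cover with group $\rho_\infty(H)$. By Step 3 and compactness of $F$, the real analytic map
$$u=(u_{\iota_j})_j:\bar F\to\prod_j\Delta_{\iota_j}$$
is proper.

Let $\theta$ be the direct sum of the corresponding Higgs fields on $\bar F$. By Proposition 4, each $\theta(v)$ is nilpotent. If $du(v)=0$, then $\theta(v)$ is also skew-Hermitian, and hence zero. So $\ker du=\ker\theta$ is a complex subspace at every point.

Let $\bar F_0$ be the Zariski open set where $v\mapsto\theta(v)$ has maximal rank. Choose $x\in\bar F_0$ lying over $U$. Then $u^{-1}(u(x))\cap\bar F_0$ is a closed complex submanifold of $\bar F_0$ of pure dimension, with tangent spaces $\ker\theta$.

This set is semianalytic and relatively compact in $\bar F$, so it has finite volume. Bishop's theorem [Bi] says that a pure-dimensional analytic set of finite volume, in the complement of an analytic set, has analytic closure. Its closure in $\bar F$ is therefore a compact analytic set.

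Let $L$ be a resolution of the component through $x$. The map $L\to X$ is generically immersive. Since it factors through $\bar F$, the representation $\rho^{ss}$ is trivial on $\pi_1L$. Take $\sigma$ from Proposition 5.

At the image in $Z'$ of a general point of $L$, the kernel of $\kappa+\sum_j\sigma_{\iota_j}$ is the image of $TL$, and $\sigma$ is positive definite on it. So $\kappa+\sum_j\sigma_{\iota_j}+\sigma$ is positive definite there. This proves the Claim.

**Conclusion.** Choose $\eta$ in the relative interior of the finite-dimensional convex cone $\mathcal C$. For each $Z$ there is $\varepsilon>0$ with $\eta-\varepsilon\eta_Z\in\mathcal C$. Computing with semipositive forms on $Z'$, we get
$$\int_Z(\eta+t[\omega])^d\ge\varepsilon^d\int_Z\eta_Z^d>0\qquad\text{for all }t\ge0 .$$

By Demailly–Păun [DP, Theorem 0.1], the Kähler cone is a connected component of the set of real $(1,1)$-classes whose top power is positive on every irreducible subvariety. The ray $\eta+t[\omega]$, $t\geq 0$, lies in this set and is Kähler for large $t$. So the null class $\eta$ is Kähler, and (N3) with $q=0$ proves Theorem A. ∎

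*Proof of Corollary B.* (1) Let $X$ be aspherical and $\rho$ faithful. If $f_*\pi_1F$ is finite, then $f$ becomes null-homotopic on a finite cover of $F$. So $f^*[\omega]=0$ and $f$ is constant. Thus $\rho$ is large. Since $\pi_1X$ is residually finite, Theorem A applies with $\Pi=1$.

(2) Take $\Pi=\Pi_0$. Atiyah's $L^2$ index theorem [At] and Theorem A give
$$\chi(X,\Omega^p_X)=\sum_q(-1)^qh^{p,q}_{(2)}(M)=(-1)^{n-p}h^{p,n-p}_{(2)}(M).$$

(3) By Lück's approximation theorem [Lü, Ch. 13], the limit equals $b_k^{(2)}(\widetilde X/\Pi_0)$, which is zero. ∎
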